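\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\erk}{erk}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Polynomial equations in arbitrary sets]{Polynomial equations in arbitrary subsets of prime fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a polynomial of degree $d$ over $\Fp$ whose rank is large in a suitable sense, we prove an asymptotic formula for the number of zeros in a product of arbitrary sets of size at least $p^{1/d+\varepsilon}$. The exponent $1/d$ is best possible, and the rank required is independent of $p$. It follows that almost every polynomial in sufficiently many variables maps every such product onto $\Fp$.
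\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $F\in\Fp[x_1,\dots,x_n]$ be a polynomial of degree $d\geq2$. For non-empty sets $A_1,\dots,A_n\subset\Fp$, put $\cA=A_1\times\dots\times A_n$ and
\[
N(b)=\#\{\mathbf x\in\cA: F(\mathbf x)=b\}.
\]
We ask how large the sets must be to guarantee that $N(b)\sim|\cA|/p$, when nothing is known about them except their size.

If the $A_i$ are intervals and $F$ has large rank, then length $p^{1/d+\varepsilon}$ is enough. This was shown by Schmidt \cite{Sc}, building on the work of Birch \cite{Bi}, and the proof depends on the geometry of numbers. For arbitrary sets, the usual estimate for bilinear character sums stops at $p^{1/2}$. Bourgain \cite{Bo} reached the size $p^{1/d+\varepsilon}$ for exponential sums with the monomial $x_1\cdots x_d$, saving a small power $p^{-\delta}$. To count solutions one has to save more than $p^{-1}$. Bourgain's savings multiply when $F$ is a sum of many such monomials in disjoint variables, but for a general polynomial the exponential sum does not factorise. As far as we know, no asymptotic formula has been available for a general polynomial and arbitrary sets of size below $p^{1/2}$.

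Two kinds of polynomial must be excluded. The product $x_1\cdots x_d$ has no zero with all $x_i\neq0$. The non-singular form $x_1^d+\dots+x_n^d$ has no zero with every $x_i^d$ in the interval $[1,p/2n]$, although for fixed $n$ and large $p$ this leaves $\gg p$ choices for each variable. Accordingly, we define the \emph{essential rank} $\erk(F)$ to be the least $r$ for which
\[
F=G_1H_1+\dots+G_rH_r+Q,
\]
where $G_i,H_i$ are homogeneous of positive degrees adding up to $d$, and each monomial of $Q$ involves at most $d-1$ distinct variables. Our main result says that there are no other obstructions.

\begin{theorem}\label{main}
Fix $d\geq2$ and $\varepsilon,K>0$. There exists $r=r(d,\varepsilon,K)$ with the following property. Let $p\geq r$, let $F\in\Fp[x_1,\dots,x_n]$ have degree $d$ and $\erk(F)\geq r$, and suppose that $|A_i|\geq p^{1/d+\varepsilon}$ for all $i$. Then, for every $b\in\Fp$,
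\[
\Big|N(b)-\frac{|\cA|}{p}\Big|\leq p^{-K}|\cA|.
\]
\end{theorem}

The exponent $1/d$ cannot be lowered. Indeed, a fixed integral form with non-negative coefficients has no zero modulo $p$ with all its variables in $[1,cp^{1/d}]$, if $c$ is small enough. Our proof uses a compactness argument, and we do not give an explicit value of $r$.

For $A_i=\Fp$, the equidistribution of polynomials of large rank is due to Green--Tao \cite{GT}, and uniformity in $p$ to Bhowmick--Lovett \cite{BL}. Gowers--Karam \cite{GoK} treat variables restricted to any subset of $\Fp$, but the rank that they need depends on $p$. Thus their theorem does not apply when the number of variables is fixed and $p\to\infty$.

A related line of work concerns the size of the image $F(\cA)$. General results for sets of size $p^{1-c}$ were obtained by Bukh--Tsimerman \cite{BT} and Tao \cite{Ta}. Arala--Chow \cite{AC} show that a generic polynomial of degree $d$ in $d+1$ variables takes almost all values once $|A_i|\geq p^{d/(d+1)+\varepsilon}$. By allowing more variables we obtain all values, with the optimal exponent.

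\begin{corollary}\label{generic}
Fix $d\geq2$ and $\varepsilon>0$, and let $n$ and $p$ be sufficiently large in terms of these. Then all but a proportion $p^{-n}$ of the polynomials $F\in\Fp[x_1,\dots,x_n]$ of degree at most $d$ satisfy $F(\cA)=\Fp$ for every choice of sets with $|A_i|\geq p^{1/d+\varepsilon}$.
\end{corollary}

The method also applies below the threshold, where intervals show that the next bound is sharp up to the factor $p^{-\varepsilon}$. Particular polynomials with this rate of growth over $\mathbb C$ are given by Garaev--Konyagin \cite{GaK}.

\begin{theorem}\label{growth}
Fix $d\geq2$ and $\varepsilon>0$. Let $F$ have degree $d$, and let $p$ and $\erk(F)$ be sufficiently large in terms of $d$ and $\varepsilon$. If $|A_i|\geq N$ for all $i$, then
\[
|F(\cA)|\geq p^{-\varepsilon}\min\{p,N^d\}.
\]
\end{theorem}

In Section \ref{local} we extend Bourgain's theorem from scalars to vectors of bounded dimension. This rests on an incidence bound whose one-dimensional case is a form of the Szemer\'edi--Trotter theorem over $\Fp$, recently proved by Lewko \cite{Le} and Miao--Xie \cite{MX}. The idea that the polynomial method gives sharp bounds of this kind in prime fields comes from that work. In Section \ref{slices} we find a long diagonal among the slices of any multilinear form of large rank. Arguments which distinguish slices of large and small rank are also used in \cite{GoK,Ka}. The last two sections combine these ingredients by induction on the degree.

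\section{Preliminaries}

We begin with some notation and the results that we quote. Write $\psi(x)=\exp(2\pi ix/p)$ and $[d]=\{1,\dots,d\}$. A random vector $X$ in a finite-dimensional $\Fp$-vector space is \emph{$\theta$-spread} if
\[
\PP(X\in W)\leq p^{-\theta\codim W}
\]
for every affine subspace $W$. A uniform element of a set $A\subset\Fp$ with $|A|\geq p^\theta$ is an example. The property is preserved by surjective linear maps and by adding an independent random vector. On considering a projection of $W$ and its fibres, one sees that a tuple of independent $\theta$-spread vectors is $\theta$-spread. By orthogonality, $X$ is $\theta$-spread provided that
\begin{equation}\label{crit}
\sum_{\xi\in\cU}|\E\,\psi(\xi(X))|\leq p^{(1-\theta)\dim\cU}
\end{equation}
for every vector space $\cU$ of linear forms.

Let $y_1,\dots,y_d$ be vectors of variables. For $U\subset[d]$, a \emph{form on $U$} is a multilinear form in $y_U=(y_k)_{k\in U}$. Its \emph{rank} $\rk$ is its partition rank. This is the least number of products $G(y_{U'})H(y_{U\setminus U'})$ of forms, with $\emptyset\neq U'\subsetneq U$, of which it is a sum. In particular, a non-zero linear form has infinite rank. A \emph{slice on $U$} of a form is obtained by substituting standard basis vectors for the $y_k$ with $k\notin U$. A \emph{restriction} is obtained by setting some of the variables equal to zero.

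The first two parts of the following lemma are the main results of Karam \cite{Ka}, and the third is due to Mili\'cevi\'c \cite[Theorem 3]{Mi}.

\begin{lemma}\label{rank}
For $d\geq2$ and $l\geq1$ there exists $L=L(d,l)$, independent of $p$, such that the following hold for every form $T$ on $[d]$.
\begin{enumerate}
\item[(i)] If $\rk T\geq L$, then some restriction of $T$ to at most $L$ coordinates of each $y_k$ has rank at least $l$.
\item[(ii)] Let each $y_k$ be indexed by $[n]$. Suppose that $\rk(T+V)\geq L$ for every $V$ whose coefficients are supported on tuples with a repeated index. Then there are disjoint sets $I_1,\dots,I_d\subset[n]$ such that the restriction of $T$ to $I_1\times\dots\times I_d$ has rank at least $l$.
\item[(iii)] If $\rk T\geq L$, then the linear form $T(\,\cdot\,,y_2,\dots,y_d)$ is zero for a proportion less than $p^{-l}$ of all $(y_2,\dots,y_d)$.
\end{enumerate}
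\end{lemma}

A \emph{block of rate $\theta$ and width $u$} is a finite tuple of independent $\theta$-spread random vectors, each of dimension between $1$ and $u$. We call these vectors its \emph{cells}. Different blocks are always independent. For blocks $y_1,\dots,y_d$ and a form $T$ on $[d]$, put
\[
\|T\|=\sup\Big|\E\,\psi(T(y))\prod_{k=1}^d\phi_k(y)\Big|,
\]
where the supremum is over functions with $|\phi_k|\leq1$ such that $\phi_k$ does not depend on $y_k$.

\begin{lemma}\label{cut}
We have $\|T+T'\|\leq p^{\rk T'}\|T\|$. Restricting $T$ to some of the cells does not decrease $\|T\|$. Finally, if $y_k^*$ is an independent copy of $y_k$, then
\[
\|T\|^{2^d}\leq\E\,\psi\big(T(y_1-y_1^*,\dots,y_d-y_d^*)\big).
\]
\end{lemma}

\begin{proof}
For the first claim use $\psi(GH)=\sum_{\lambda\in\Fp}1_{G=\lambda}\,\psi(\lambda H)$. For the second, condition on the discarded cells. Each term of $T$ that involves one of them then omits a block. The last claim follows from $d$ applications of Cauchy's inequality.
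\end{proof}

We also need two facts about polynomials in $z=(z_1,\dots,z_u)$.

\begin{lemma}\label{mult}
Let $Y\subset\Fp^u$ be a set on which no non-zero polynomial of degree at most $D$ vanishes. A non-zero polynomial that vanishes to order at least $uh$ at each point of $Y$ has degree at least $hD$.
\end{lemma}

\begin{proof}
Let $I$ be the homogeneous ideal of $Y$ in projective $u$-space. By Hochster--Huneke \cite[Theorem 1.1]{HH}, the symbolic power $I^{(uh)}$ is contained in $I^h$. Apply this to the homogenised polynomial.
\end{proof}

The next lemma is the classical one on generalised Wronskians. We include a proof because the characteristic is positive.

\begin{lemma}\label{wron}
Let $f_1,\dots,f_v\in\Fp[z]$ be linearly independent and of degree less than $p$. Then $\det(\partial^{\lambda_i}f_j)\neq0$ for some multi-indices $\lambda_1,\dots,\lambda_v$ with $|\lambda_i|<v$.
\end{lemma}

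\begin{proof}
Let $N_h$ be the space of $\phi\in\Fp(z)^v$ with $\sum_j\phi_j\partial^\lambda f_j=0$ for all $|\lambda|\leq h$. If $N_h=N_{h+1}$, then $N_h$ is stable under each $\partial/\partial z_i$. Its reduced echelon basis is then killed by these derivations, and so has entries in $\Fp(z_1^p,\dots,z_u^p)$. The $f_j$ are linearly independent over this field, whence $N_h=0$. Since $\dim N_0=v-1$, it follows that $N_{v-1}=0$.
\end{proof}

\section{Exponential sums in bounded dimension}\label{local}

In this section implied constants may depend on the dimensions and the rates, and $p$ is taken sufficiently large in terms of them.

\subsection{A zero estimate}
A spread vector may well lie on a hypersurface of small degree, but a sum of several such vectors rarely does. The proof is a probabilistic version of the zero estimates of Masser--W\"ustholz \cite{MW}.

\begin{lemma}\label{zero}
Let $X_1,\dots,X_u$ be independent $\theta$-spread vectors in $\Fp^u$, and let $0<\tau<1$. If $P$ is a non-zero polynomial of degree $D\leq\tau^2p^\theta$, then
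\[
\PP\big(P(X_1+\dots+X_u)=0\big)\leq2u\tau.
\]
\end{lemma}

\begin{proof}
Note that $\theta\leq1$, so that $D<p$. For an irreducible variety $V\subset\overline{\mathbb F}_p^{\,u}$, let $f_j(V)$ be the probability that $P$ vanishes on $V+X_1+\dots+X_j$. We show by induction that
\begin{equation}\label{fj}
f_j(V)\leq2j\tau\quad\text{whenever }\dim V\geq u-j.
\end{equation}
The case $j=0$ is clear, and the case $j=u$ gives the lemma. Assume \eqref{fj} for some $j<u$ and put $k=u-j-1$. Let $\mathcal Y$ be the set of irreducible $Y$ of dimension $k$ with $f_j(Y)\geq(2j+1)\tau$.

Let $h_1,\dots,h_{j+1}$ be independent copies of $X_1+\dots+X_j$. Consider chains $V_0\supset\dots\supset V_{j+1}$, starting from the whole space, in which $P(x+h_i)$ does not vanish on $V_{i-1}$ and $V_i$ is a component of its zero set in $V_{i-1}$. By B\'ezout's theorem, at most $D^{j+1}$ varieties occur as $V_{j+1}$. Suppose that $Y\in\mathcal Y$ and that $V_{i-1}\supset Y$ has been chosen. By \eqref{fj}, with probability at least $\tau$ the polynomial $P(x+h_i)$ vanishes on $Y$ but not on $V_{i-1}$, and then we may choose $V_i\supset Y$. Thus $Y$ ends a chain with probability at least $\tau^{j+1}$, and so
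\[
|\mathcal Y|\leq(D/\tau)^{j+1}\leq(\tau p^\theta)^{j+1}.
\]

For $Y\in\mathcal Y$, consider the subspace $H=\{x\in\Fp^u:Y+x=Y\}$ and its span $\overline H$ over $\overline{\mathbb F}_p$. A polynomial of degree less than $p$ that vanishes on $Y$ also vanishes on $Y+\overline H$. Hence the closure of $Y+\overline H$ has $f_j>2j\tau$, and \eqref{fj} gives $\dim H\leq k$. For any irreducible $V$ of dimension at least $k$ we therefore have $\PP(V+X_{j+1}=Y)\leq p^{-\theta(j+1)}$. It follows that
\[
f_{j+1}(V)=\E f_j(V+X_{j+1})\leq(2j+1)\tau+|\mathcal Y|p^{-\theta(j+1)}\leq(2j+2)\tau.\qedhere
\]
\end{proof}

\subsection{An incidence bound}

\begin{lemma}\label{inc}
Let $u_1,u_2\leq u$ and $m\geq1$, and let $B:\Fp^{u_1}\times\Fp^{u_2}\to\Fp^m$ be a bilinear map whose image spans $\Fp^m$. Let $D_1\geq6u^2$ and $D_2\geq1$ be integers, and let $0<\kappa\leq1$. Let $X$ and $Z$ be independent random vectors. Suppose that each non-zero polynomial of degree at most $2D_1$ vanishes at $X$, and each one of degree at most $D_2$ vanishes at $Z$, with probability at most $\kappa/100$. If $C\subset\Fp^m$ is non-empty and
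\[
\PP\big(b+B(X,Z)\in C\big)\geq\kappa\quad\text{for all }b\in C,
\]
then $|C|\gg\kappa(\log p)^{-1}\min\{p,D_1D_2\}^m$.
\end{lemma}

\begin{proof}
We first replace $X$ by a small sample. Put $N_0=(2D_1+1)^{u_1}$ and $M=\lceil8\kappa^{-1}N_0\log_2p\rceil$, and take independent copies $a_1,\dots,a_M$ of $X$. A given non-zero polynomial of degree at most $2D_1$ vanishes at $L=\lceil\kappa M/8\rceil$ or more of them with probability at most $\binom ML(\kappa/100)^L\leq4^{-L}\leq p^{-2N_0}$. There are at most $p^{N_0}$ such polynomials. Thus, except with probability $1/p$,
\begin{equation}\label{sample}
\deg P\leq2D_1\ \text{ and }\ \#\{i:P(a_i)=0\}\geq\kappa M/8\quad\Longrightarrow\quad P=0.
\end{equation}
Some hyperplane contains $X$ with probability at least $1/p$, so $1/p<\kappa/2$. Moreover, the inequality
\begin{equation}\label{dense}
\sum_{i\leq M}\sum_{b\in C}\PP_Z\big(b+B(a_i,Z)\in C\big)\geq\kappa M|C|/2
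\end{equation}
holds with probability at least $\kappa/2$. We fix a sample satisfying both \eqref{sample} and \eqref{dense}.

Call the pairs $(i,b)\in[M]\times C$ \emph{flats} and the pairs $(z,c)\in\Fp^{u_2}\times C$ \emph{points}. They are incident if $c=b+B(a_i,z)$, and this incidence has weight $\PP(Z=z)$. Repeatedly delete any flat whose remaining incidences have total weight less than $\kappa/8$, and any point lying on fewer than $\kappa M/8$ remaining flats. The weight lost is at most $\kappa M|C|/4$, so by \eqref{dense} some flats and points remain. From now on we consider only these. Distinct flats through a point have distinct indices $i$.

Consider polynomials $W(a,z,c)$ of degree at most $D_1$ in $a$ and at most $E$ in $(z,c)$. We say that $W$ vanishes on $(i,b)$ if $W(a_i,z,b+B(a_i,z))$ is the zero polynomial in $z$. This imposes at most $\binom{E+u_2}{u_2}$ linear conditions, while $W$ has $\gg D_1^{u_1}E^m\binom{E+u_2}{u_2}$ coefficients. Hence some $W\neq0$ vanishes on every flat, with
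\[
E\ll(\kappa^{-1}|C|\log p)^{1/m}.
\]
It suffices to prove that $E\gg D_1D_2$ under the assumption $E<p$.

Choose such a $W$ of least degree in $c$. This degree is positive, since otherwise \eqref{sample} would show that $W=0$. Thus some $\partial W/\partial c_l$ is non-zero, and by minimality it fails to vanish on some flat $(i_0,b_0)$. Put $\widetilde W(a,b,z)=W(a,z,b+B(a,z))$ and
\[
g(z)=\nabla_a\widetilde W(a_{i_0},b_0,z),\qquad h(z)=\nabla_b\widetilde W(a_{i_0},b_0,z).
\]
The entries of $g$ and $h$ have degree at most $E$, and $h\neq0$.

Let $(z_0,c_0)$ be a point on $(i_0,b_0)$, and consider
\[
W\big(a,z_0+t,c_0+B(a,t)\big)=\widetilde W\big(a,c_0-B(a,z_0),z_0+t\big).
\]
The left-hand side shows that the coefficient of a monomial of degree $j$ in $t$ has degree at most $D_1+j$ in $a$. The right-hand side shows that it vanishes at $a=a_i$ for each flat $(i,b)$ through the point. By \eqref{sample}, it is identically zero when $j\leq D_1$. We now differentiate with respect to $a$ at $a_{i_0}$, in a direction $\alpha\in\Fp^{u_1}$. This shows that
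\[
f_{\alpha,z_0}(z)=\alpha\cdot g(z)-B(\alpha,z_0)\cdot h(z)
\]
vanishes to order greater than $D_1$ at $z=z_0$.

The set of $z_0$ for which every $f_{\alpha,z_0}$ is the zero polynomial is empty or an affine subspace. It is not the whole space, because $h\neq0$ and the image of $B$ spans. Let $Y$ consist of the other $z_0$ that come from points on $(i_0,b_0)$. Then $\PP(Z\in Y)\geq\kappa/8-\kappa/100>\kappa/100$, so no non-zero polynomial of degree at most $D_2$ vanishes on $Y$.

The entries of $g$ and $h$ span a space of dimension $v\leq u_1+m\leq2u^2$. Lemma \ref{wron} provides a non-zero Wronskian $\Delta$ of this space, of degree at most $vE$. A change of basis multiplies $\Delta$ by a constant. Taking a basis that contains a non-zero $f_{\alpha,z_0}$, we see that $\Delta$ vanishes to order at least $D_1-v$ at each $z_0\in Y$. Lemma \ref{mult} now yields $vE\geq\lfloor(D_1-v)/u_2\rfloor D_2\gg D_1D_2$.
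\end{proof}

\subsection{Exponential sums}
We pass from incidences to exponential sums by taking convolution powers until they stop flattening, as in \cite{BGK,Bo}.

\begin{lemma}\label{bil}
Let $\theta_1,\theta_2>0$, let $0<\theta<\min\{1,\theta_1+\theta_2\}$ and let $u\geq1$. There exists $\eta>0$ with the following property. Let $X_1,X_2$ be independent vectors of dimension at most $u$, where $X_i$ is $\theta_i$-spread. Then any $m$-dimensional space $\cU$ of bilinear forms contains at most $p^{(1-\theta)m}$ forms $\xi$ with
\begin{equation}\label{large}
\E_{X_1}\big|\E_{X_2}\psi(\xi(X_1,X_2))\big|\geq p^{-\eta}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $m\geq1$. A basis of $\cU$ defines a bilinear map $B$ whose image spans $\Fp^m$. Let $X$ be a sum of $u$ independent differences of two copies of $X_1$, and define $Z$ from $X_2$ in the same way. The law $\nu$ of $B(X,Z)$ is symmetric, with $0\leq\widehat\nu\leq1$. By two applications of H\"older's inequality, \eqref{large} implies that $\widehat\nu(\xi)\geq p^{-4u^2\eta}$.

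Put $\theta_0=\min\{1,\theta_1+\theta_2\}$ and choose $\sigma>0$ with $13\sigma\leq\theta_0-\theta$ and $4\sigma<\min\{\theta_1,\theta_2\}$. The sums $I_r=\sum_\xi\widehat\nu(\xi)^{2r}$ lie between $1$ and $p^m$, so $I_{r+1}\geq p^{-\sigma}I_r$ for some $0\leq r\leq m/\sigma$. Let $\rho$ be the $r$-fold convolution of $\nu$. By Parseval's identity, $I_r=p^m\|\rho\|_2^2$ and
\[
\langle\rho*\nu,\rho\rangle\geq p^{-\sigma}\|\rho\|_2^2.
\]
Let $C_0$ be the set on which $\rho\geq\frac14p^{-\sigma}\|\rho\|_2^2$. Then $|C_0|\leq4p^{m+\sigma}/I_r$, and the part of $\rho$ outside $C_0$ has $\ell^2$-norm at most $\frac12p^{-\sigma/2}\|\rho\|_2$. Now $\langle f*\nu,f\rangle^{1/2}$ is a seminorm bounded by $\|f\|_2$. The triangle inequality therefore shows that the matrix $(\nu(c-b))_{b,c\in C_0}$ has operator norm at least $\frac14p^{-\sigma}$.

Put $\kappa=p^{-2\sigma}/100$. We claim that some non-empty $C\subset C_0$ satisfies $\nu(C-b)\geq\kappa$ for all $b\in C$. If not, we can order $C_0$ so that the upper triangular part of the matrix has row sums less than $\kappa$. Its column sums are at most $1$, so its norm is at most $\sqrt\kappa$. The whole matrix then has norm at most $2\sqrt\kappa<\frac14p^{-\sigma}$, which is a contradiction.

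Put $\tau=\kappa/(200u)$ and $D_i=\lfloor\tau^2p^{\theta_i}/2\rfloor\gg p^{\theta_i-4\sigma}$. After conditioning on the surplus summands, Lemma \ref{zero} shows that $X$ and $Z$ satisfy the hypotheses of Lemma \ref{inc}. Hence $|C_0|\gg p^{(\theta_0-8\sigma)m-2\sigma}/\log p$, and so $I_r\leq p^{(1-\theta_0+12\sigma)m}$. At most $p^{8u^2r\eta}I_r$ forms satisfy \eqref{large}, and we take $\eta=\sigma^2/(8u^2)$.
\end{proof}

\begin{lemma}\label{moment}
Let $k,u\geq1$, let $\theta_1,\dots,\theta_k>0$ and let $0<\theta<\min\{1,\theta_1+\dots+\theta_k\}$. There exists an integer $s\geq1$ with the following property. Let $X_1,\dots,X_k$ be independent vectors of dimension at most $u$, where $X_i$ is $\theta_i$-spread. Then, for every space $\cU$ of $k$-linear forms,
\[
\sum_{\xi\in\cU}\big|\E\,\psi(\xi(X_1,\dots,X_k))\big|^s\leq p^{(1-\theta)\dim\cU}.
\]
\end{lemma}

\begin{proof}
For $k=1$ this follows from Parseval's identity, with $s=2$. For $k=2$ it follows from Lemma \ref{bil}, applied with a slightly larger $\theta$, on taking $s\geq u^2/\eta$. Let $k\geq3$, and choose $0<\theta'<\min\{1,\theta_1+\theta_2\}$ with $\theta<\theta'+\theta_3+\dots+\theta_k$. Let $W$ be a sum of $s'$ independent differences of two copies of $X_1\otimes X_2$. By the case $k=2$ and \eqref{crit}, the vector $W$ is $\theta'$-spread if $s'$ is large enough. Regarding $\xi$ as a $(k-1)$-linear form, H\"older's inequality gives
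\[
\big|\E\,\psi(\xi(X_1,\dots,X_k))\big|^{2s'}\leq\E\,\psi(\xi(W,X_3,\dots,X_k)),
\]
and the result follows by induction.
\end{proof}

\section{Slices of multilinear forms}\label{slices}

Here and in Section \ref{error} it is convenient to work with sequences. Fix a non-principal ultrafilter on $\mathbb N$. The prime $p$, the blocks, the forms and any choices of coordinates or scalars depend on an index in $\mathbb N$, and $p\to\infty$. The rates, the widths and the degree are fixed, as is the number of terms in any finite list. An assertion is understood to hold for a set of indices in the ultrafilter, so that the scalars form a field.

A form is \emph{degenerate} if its rank is bounded. Thus a degenerate linear form is zero. Let $\cP_U$ be the vector space of forms on $U$ modulo degenerate ones. If a quantity is bounded for every choice of a coordinate, or of a tuple of coordinates, then it is bounded uniformly, since we may make the worst choice at each index.

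A form is \emph{$U$-split} if it is a sum of boundedly many products $GH$ of forms on complementary sets, both of which meet $U$. Such a form becomes degenerate when any of the $y_k$ with $k\notin U$ are specialised.

\begin{lemma}\label{split}
Let $f$ be a form on $E$ and let $\emptyset\neq U\subset E$. Suppose that all slices of $f$ on sets $U'$ with $U\subsetneq U'\subset E$ are degenerate. Then
\[
f=\sum_{a=1}^{\rho}h_a(y_{E\setminus U})g_a(y_U)+f',
\]
where $\rho$ is bounded and $f'$ is $U$-split. If the slices on $U$ are degenerate too, then $f$ is $U$-split.
\end{lemma}

\begin{proof}
Consider expressions $f=\sum_ah_ag_a+f'$ with boundedly many terms, where $f'$ is $U$-split, $g_a$ is a form on some $U_a\supset U$ and $h_a\neq0$ is a form on $E\setminus U_a$. One such expression is $f=1\cdot f$. Choose one that minimises the number of terms with $|U_a|=|E|$, then the number with $|U_a|=|E|-1$, and so on.

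Let $U'$ be a largest set among the $U_a$, and suppose that the slices of $f$ on $U'$ are degenerate. Substitute basis vectors $\mathbf e$ outside $U'$, chosen so that $h_a(\mathbf e)\neq0$ for some $a$ with $U_a=U'$. A term with $U_a\neq U'$ remains a non-trivial product, so $\sum_{U_a=U'}h_a(\mathbf e)g_a$ is degenerate. Thus one of these $g_a$ is a linear combination of the others and of boundedly many products. Each product is either $U$-split or has a factor on a proper subset of $U'$ containing $U$. Substituting for $g_a$ contradicts minimality. Both assertions follow.
\end{proof}

\begin{lemma}\label{level}
Let $T$ be a non-degenerate form on $[d]$, where $d\geq2$. After subtracting a degenerate form from $T$, we can find $\emptyset\neq U\subsetneq[d]$ such that
\begin{enumerate}
\item[(i)] all slices of $T$ on sets $U'$ with $U\subsetneq U'\subsetneq[d]$ are degenerate;
\item[(ii)] the slices of $T$ on $U$ span an infinite-dimensional subspace of $\cP_U$.
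\end{enumerate}
\end{lemma}

\begin{proof}
List the non-empty proper subsets of $[d]$ in order of non-increasing size. Suppose that all slices on the sets preceding $U$ are degenerate. If (ii) holds then we are done. Otherwise, let $g_1,\dots,g_l$ represent a basis of the span in (ii), and put $S=[d]\setminus U$. There are forms $\beta_1,\dots,\beta_l$ on $S$ such that the slices on $U$ of
\[
T'=T-\sum_{b=1}^l\beta_b(y_S)g_b(y_U)
\]
have uniformly bounded rank. If $|U|=1$ then $T'=0$, which is impossible. It therefore suffices to take $|U|\geq2$ and to show that the slices of $T'$ on each earlier set $U''$ are still degenerate, since we may then continue with $T'$.

Such a set has $|U''|\geq2$ and is not contained in $U$. If it meets both $U$ and $S$, then the slices of $\beta_bg_b$ on $U''$ have rank at most one. So let $U''\subset S$. We must show that the slices of $\beta_b$ on $U''$ are degenerate.

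Fix $x\in U$. By Lemma \ref{split}, every slice of $T$ on $[d]\setminus\{x\}$ is $U''$-split, with at most $\rho$ products, say. Suppose that some slice of some $\beta_b$ on $U''$ is non-degenerate. By Lemma \ref{rank}(i), we may restrict $y_S$ to boundedly many coordinates so that $\beta_b$ still has a slice on $U''$ of rank greater than $l\rho$. After this restriction $T'$ has boundedly many slices on $U$. Write each as a bounded sum of products, and let $G_1,\dots,G_h$ be the factors that do not involve $y_x$.

Let $\mathcal Z$ be the set of $y_U$ for which $y_x$ is a basis vector and $G_1=\dots=G_h=0$. By Warning's theorem, the common zeros of the $G_i$ have density at least $p^{-hd}$. By Lemma \ref{rank}(iii), no non-trivial combination of the $g_b$ can therefore vanish on $\mathcal Z$. Thus there are $l$ points of $\mathcal Z$ at which the vectors $(g_1,\dots,g_l)$ are linearly independent. At each of these points the restricted forms satisfy
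\[
T(\,\cdot\,,y_U)=\sum_bg_b(y_U)\beta_b.
\]
The left-hand side is a specialisation of a slice of $T$ on $[d]\setminus\{x\}$, so its slices on $U''$ have rank at most $\rho$. Solving for $\beta_b$, we find that its slices on $U''$ have rank at most $l\rho$, which is a contradiction.
\end{proof}

\begin{lemma}\label{diag}
Let $T$ be a non-degenerate form in blocks $y_1,\dots,y_d$, where $d\geq2$. There are a partition $[d]=S\sqcup U$ into non-empty sets and a constant $\rho_0$ such that the following holds for every fixed $R\geq1$. We can restrict each $y_k$ with $k\in S$ to $R$ distinct cells $y_{k,1},\dots,y_{k,R}$, and subtract a form of rank at most $\rho_0$, so that $T$ becomes
\begin{equation}\label{T0}
T_0=\sum_{t=1}^R\sum_{a=1}^{m_t}c_{t,a}\big((y_{k,t})_{k\in S}\big)\,q_{t,a}(y_U)+J(y_S,y_U).
\end{equation}
Here $m_t\geq1$, the forms $c_{t,1},\dots,c_{t,m_t}$ are linearly independent for each $t$, the $q_{t,a}$ are together linearly independent in $\cP_U$, and the slices of $J$ on $U$ are degenerate.
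\end{lemma}

\begin{proof}
Take $T$ and $U$ as in Lemma \ref{level}. A slice on $U$ uses one coordinate, and so one cell, of each $y_k$ with $k\in S$. By (i) and Lemma \ref{split}, the slices that use a given cell span a subspace of $\cP_U$ of uniformly bounded dimension. By (ii) there are slices $s_1,s_2,\dots$ that are linearly independent in $\cP_U$. Let $y_{k,t}$ be the cells used by $s_t$, and let $E_t\subset\cP_U$ be spanned by the slices that use at least one of them. The dimensions of the $E_t$ are bounded.

Choose a finite-dimensional $E_0\subset\cP_U$, and an infinite set of $t$, such that $\dim(E_t+E_0)/E_0$ is constant on this set and as small as possible. For any finite-dimensional $E'\supset E_0$, all but finitely many of these $E_t$ have the same dimension modulo $E'$. We can therefore select an infinite subsequence along which the spaces $E_t$ are independent modulo $E_0$. Discarding finitely many terms and renumbering, we may also assume that $s_t\notin E_0$.

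Now $E_t\cap E_{t'}\subset E_0$ for $t\neq t'$. In particular $y_{k,t}$ and $y_{k,t'}$ are distinct cells, since otherwise $s_t\in E_0$. Moreover, a slice that uses cells with two different values of $t$ lies in $E_0$. Let $q_{t,1},\dots,q_{t,m_t}$ represent a basis, modulo $E_0$, of the span of the slices that use only the cells $y_{k,t}$. Expand each slice of the restricted form in terms of the $q_{t,a}$, representatives of a basis of $E_0$, and a degenerate remainder. The terms coming from $E_0$ make up a form of rank at most $\dim E_0$, which does not depend on $R$. The other terms give \eqref{T0}.
\end{proof}

\section{The main term}\label{mainterm}

By orthogonality, we have
\begin{equation}\label{orth}
N(b)=\frac{|\cA|}{p}+\frac1p\sum_{\lambda\in\Fp^*}\psi(-\lambda b)\sum_{\mathbf x\in\cA}\psi(\lambda F(\mathbf x)).
\end{equation}
The following estimate, proved in the next section, shows that the first term dominates.

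\begin{theorem}\label{multi}
Fix $d\geq2$, $u\geq1$, $K>0$ and $\theta_1,\dots,\theta_d>0$ with $\theta_1+\dots+\theta_d>1$. Let $y_1,\dots,y_d$ be blocks of these rates and of width $u$, and let $T$ be a form on $[d]$. If $p$ and $\rk T$ are sufficiently large in terms of the fixed parameters, then $\|T\|\leq p^{-K}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma$ be the $d$-linear form whose coefficient at a tuple $(i_1,\dots,i_d)$ of distinct indices is the coefficient of $x_{i_1}\cdots x_{i_d}$ in $F$, the other coefficients being zero. For $V$ as in Lemma \ref{rank}(ii), every monomial of $d!F(\mathbf x)-(\Gamma+V)(\mathbf x,\dots,\mathbf x)$ involves at most $d-1$ variables. Hence $\rk(\Gamma+V)\geq\erk(F)$ if $p>d$. It follows that there are disjoint sets $I_1,\dots,I_d$ on which the restriction $T$ of $\Gamma$ has rank as large as we please, provided that $r$ is large enough.

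Take $\mathbf x$ uniform in $\cA$ and put $y_k=(x_i)_{i\in I_k}$. These are blocks of width $1$ and rate $1/d+\varepsilon$. Once the other variables are fixed, we have
\begin{equation}\label{FT}
F=T(y_1,\dots,y_d)+\sum_{k=1}^dF_k,
\end{equation}
where $F_k$ does not depend on $y_k$. Thus $|\E\,\psi(\lambda F(\mathbf x))|\leq\|\lambda T\|\leq p^{-K}$ for $\lambda\neq0$, and we conclude using \eqref{orth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{generic}]
Take $r=r(d,\varepsilon,2)$. If $\erk(F)<r$, then the coefficients of the $\binom nd$ square-free monomials of degree $d$ are determined by the $G_i$ and $H_i$. There are $p^{O(n^{d-1})}$ choices for these, which is at most $p^{\binom nd-n}$ for large $n$. For all other $F$, Theorem \ref{main} gives $N(b)>0$ for every $b$.
\end{proof}

\section{Error term}\label{error}

It remains to prove Theorem \ref{multi}. If it fails, then there is a sequence of counterexamples in which $p$ and $\rk T$ tend to infinity. In the language of Section \ref{slices}, we must therefore show that a non-degenerate form has $\|T\|\leq p^{-K}$ for every fixed $K$. We argue by induction on $d$, alternating between systems and single forms.

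\subsection{Treatment of systems of forms}
Throughout this subsection $e\geq1$, and if $e\geq2$ we assume that Theorem \ref{multi} holds with $e$ in place of $d$, for all rates and widths. Let $y=(z,y')$ consist of $e$ blocks, of which $z$ is the first, with rates $\theta_1,\dots,\theta_e>0$. Fix
\[
0<\theta<\min\{1,\theta_1+\dots+\theta_e\},
\]
and let $q=(q_1,\dots,q_m)$ be forms that are linearly independent in $\cP_{[e]}$.

\begin{lemma}\label{coll}
If $z^*$ is an independent copy of $z$, then $\PP\big(q(z-z^*,y')=0\big)\leq p^{-\theta m}$.
\end{lemma}

\begin{proof}
For $e=1$ this holds because $z-z^*$ is $\theta_1$-spread. Let $e\geq2$ and suppose that the bound fails. Put
\[
\Phi(c,y')=\big|\E_z\psi(c\cdot q(z,y'))\big|^2\qquad(c\in\Fp^m),
\]
so that $\E_{y'}\sum_c\Phi(c,y')>p^{(1-\theta)m}$. Choose $\gamma$ with $0<\gamma<1-\theta$ and $\gamma+\theta_1+\dots+\theta_e>1$. Then $\sum_c\Phi(c,y')>p^{\gamma m}$ for a set of $y'$ of probability at least $p^{-m}$.

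For each such $y'$, choose a linear subspace $W\subset\Fp^m$ that maximises
\[
p^{-\gamma\dim W}\sum_{c\in W}\Phi(c,y').
\]
The maximum exceeds $1$, so $W\neq0$. Since $\Phi(\,\cdot\,,y')$ is the Fourier transform of a probability measure, its sum over an affine subspace is at most its sum over the parallel linear subspace. Hence the probability measure $\mu_{y'}$ on $W$ proportional to $\Phi(\,\cdot\,,y')$ is $\gamma$-spread. The same $W$ occurs for all $y'$ in a set $\Omega$ of probability at least $p^{-m-m^2}$.

Pick $c_0\in W\setminus\{0\}$. The form $c_0\cdot q$ is non-degenerate. By Lemma \ref{rank}(i), it remains so when $z$ is restricted to a suitable family of cells $(z_j)_{j\in I}$ with $|I|\leq p$. Choose $0<\theta''<\theta'<\min\{1,\gamma+\theta_1\}$ with
\begin{equation}\label{rates}
\theta''+\theta_2+\dots+\theta_e>1.
\end{equation}

Fix $y'\in\Omega$. For $j\in I$, let $\Xi_j$ be the set of bilinear forms $\xi$ that satisfy \eqref{large} when $X_1$ has law $\mu_{y'}$ and $X_2=z_j$. By Lemma \ref{bil}, there is a fixed $\eta>0$ for which $|\Xi_j\cap\cU|\leq p^{(1-\theta')\dim\cU}$ for every space $\cU$. Draw $c_1,\dots,c_s$ independently from $\mu_{y'}$. If $u$ is the width of $z$, then
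\[
\sum_{j\in I}\sum_{\xi\notin\Xi_j}\prod_{l=1}^s\big|\E_{z_j}\psi(\xi(c_l,z_j))\big|
\]
has mean at most $p^{1+mu-\eta s}$. We fix $s$ so that this is at most $1/p$. Also, each $c_l$ has $\Phi(c_l,y')<p^{-m-1}$ with probability at most $1/p$. Thus we can choose $c_1,\dots,c_s$ so that the displayed sum is at most $1$ and
\begin{equation}\label{Phi}
\Phi(c_l,y')\geq p^{-m-1}\qquad(1\leq l\leq s).
\end{equation}
Taking independent copies $z_j^{(l)}$ and $\tilde z_j^{(l)}$ of $z_j$, put
\[
w_j=\sum_{l=1}^sc_l\otimes\big(z_j^{(l)}-\tilde z_j^{(l)}\big).
\]
We regard $w_j$ as a vector in the tensor product of $W$ with the space containing $z_j$. Its Fourier coefficients over a space $\cU$ sum to at most $p^{(1-\theta')\dim\cU}+1$. By \eqref{crit}, the tuple $w=(w_j)_{j\in I}$ is a block of rate $\theta''$ and width $mu$.

There are at most $p^{ms}$ tuples $(c_1,\dots,c_s)$. We fix one that has been chosen for a set of $y'$ of probability at least $p^{-m-m^2-ms}$. Define an $e$-linear form $T'$ by $T'(c\otimes z,y')=c\cdot q(z,y')$, for $c\in W$ and $z$ supported on the cells in $I$. It is non-degenerate, since it specialises to the restriction of $c_0\cdot q$. Now $\Phi$ is a product of one factor in $[0,1]$ for each cell of $z$, and so \eqref{Phi} gives
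\[
\E\,\psi(T'(w,y'))\geq\E_{y'}\prod_{l=1}^s\Phi(c_l,y')\geq p^{-m-m^2-ms-(m+1)s}.
\]
The exponent is fixed. In view of \eqref{rates}, this contradicts Theorem \ref{multi} for $e$ blocks.
\end{proof}

The next result allows the values of $q$ to be compared with any bounded number of forms of smaller degree. It is important that the bound does not depend on this number.

\begin{lemma}\label{list}
Let $\omega=(\omega_1,\dots,\omega_h)$ be forms on non-empty proper subsets of $[e]$. For each $v\in\Fp^h$, let $\Sigma(v)\subset\Fp^m$ have at most $p^{\alpha m}$ elements. Then
\[
\PP\big(q(y)\in\Sigma(\omega(y))\big)^2\leq p^{1-(\theta-\alpha)m}.
\]
\end{lemma}

\begin{proof}
Write $\pi$ for the probability. If $e=1$ then $h=0$, and the result follows from Cauchy's inequality and Lemma \ref{coll}. Otherwise put $t=h+1$ and take $t$ independent copies of each block other than $z$. This gives points $y'_{\mathbf a}$ indexed by $\mathbf a\in[t]^{e-1}$. By $e-1$ applications of H\"older's inequality, the event holds at all the points $(z,y'_{\mathbf a})$ with probability at least $\pi^{t^{e-1}}$.

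Fix the $y'_{\mathbf a}$. This determines each $\omega_i$ that does not involve $z$. Any other $\omega_i$ omits a block of $y'$, so its values at the points $(z,y'_{\mathbf a})$ are given by at most $t^{e-2}$ scalars. When the event holds at every point, the array $(q(z,y'_{\mathbf a}))_{\mathbf a}$ therefore lies in a set that does not depend on $z$ and has at most $p^{ht^{e-2}+\alpha mt^{e-1}}$ elements.

Regard the $t$ copies of a block as a single block. The array then consists of $mt^{e-1}$ forms that are independent in $\cP_{[e]}$, since any non-trivial combination of them restricts to a non-trivial combination of the $q_i$. Cauchy's inequality and Lemma \ref{coll} give
\[
\pi^{2t^{e-1}}\leq p^{ht^{e-2}+\alpha mt^{e-1}}\,p^{-\theta mt^{e-1}},
\]
and the result follows on taking roots.
\end{proof}

\subsection{Treatment of a single form}

\begin{proof}[Proof of Theorem \ref{multi}]
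By the induction hypothesis, Lemma \ref{list} is available for $1\leq e<d$. No hypothesis is needed when $d=2$. Let $T$ be non-degenerate, and take $S$, $U$ and $\rho_0$ from Lemma \ref{diag}. Since the rates are positive and their sum exceeds $1$, we can choose $\theta,\theta'>0$ with
\[
\theta<\min\Big\{1,\sum_{k\in U}\theta_k\Big\},\qquad\theta'<\min\Big\{1,\sum_{k\in S}\theta_k\Big\},\qquad\theta+\theta'>1.
\]
Let $s$ be given by Lemma \ref{moment} for $u$, $\theta'$ and the rates $(\theta_k)_{k\in S}$. Put
\[
\delta=\frac{\theta+\theta'-1}{2s+2},\qquad\alpha=1-\theta'+2s\delta=\theta-2\delta.
\]

Now fix $R$, and note that $\delta$ and $\rho_0$ do not depend on it. By Lemma \ref{cut},
\begin{equation}\label{reduce}
\big(p^{-\rho_0}\|T\|\big)^{2^d}\leq\E\,\psi(T_0(y)),
\end{equation}
where each block has been replaced by the difference of two copies. This does not alter the rates. Write \eqref{T0} as $T_0=c(y_S)\cdot q(y_U)+J$, where $c$ and $q$ have $m=\sum_tm_t\geq R$ entries. The boundedly many slices of $J$ on $U$ are bounded sums of products. Let $\omega$ list all their factors, so that $J=f(y_S,\omega(y_U))$ for some function $f$. For each value $v$ of $\omega$, define
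\[
\Sigma(v)=\Big\{\xi\in\Fp^m:\big|\E_{y_S}\psi\big(\xi\cdot c(y_S)+f(y_S,v)\big)\big|\geq p^{-\delta m}\Big\}.
\]

Put $\varphi(\xi)=|\E\,\psi(\xi\cdot c(y_S))|$. This factorises over $t$, because the cells $y_{k,t}$ are independent. Applying Lemma \ref{moment} to each factor, we find that $\sum_\xi\varphi(\xi)^s\leq p^{(1-\theta')m}$. Suppose that $\Sigma(v)$ is non-empty. On summing over it and applying Cauchy's inequality in $y_S$, we obtain
\[
p^{-2\delta m}\leq\frac1{|\Sigma(v)|^2}\sum_{\xi,\xi'\in\Sigma(v)}\varphi(\xi-\xi')\leq\Big(\frac1{|\Sigma(v)|}\sum_{\xi}\varphi(\xi)^s\Big)^{1/s}.
\]
Hence $|\Sigma(v)|\leq p^{\alpha m}$. Lemma \ref{list} now shows that
\[
\E\,\psi(T_0(y))\leq p^{-\delta m}+\PP\big(q(y_U)\in\Sigma(\omega(y_U))\big)\leq p^{1-\delta R}.
\]
Inserting this into \eqref{reduce} and taking $R$ large enough, we obtain $\|T\|\leq p^{-K}$.
\end{proof}

In particular, Lemma \ref{coll} holds for every $e$.

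\begin{proof}[Proof of Theorem \ref{growth}]
Suppose that there is a sequence of counterexamples in which $p$ and $\erk(F)$ tend to infinity. Necessarily $N\geq p^{\varepsilon/d}$, so the limit $\lambda$ of $\log N/\log p$ along the ultrafilter is positive. As in Section \ref{mainterm}, we may fix some variables so that \eqref{FT} holds with $T$ non-degenerate. Any positive number less than $\lambda$ is a rate for the blocks $y_k$.

Take independent copies $z,z^*$ of $y_1$, and $y_k^{(0)},\dots,y_k^{(t)}$ of $y_k$ for $k\geq2$. By Cauchy's inequality, the equations
\[
F\big(z,y_2^{(a_2)},\dots,y_d^{(a_d)}\big)=F\big(z^*,y_2^{(a_2)},\dots,y_d^{(a_d)}\big)\qquad(0\leq a_k\leq t)
\]
hold simultaneously with probability at least $|F(\cA)|^{-(t+1)^{d-1}}$. By \eqref{FT}, alternating sums of them give
\[
T\big(z-z^*,y_2^{(a_2)}-y_2^{(0)},\dots,y_d^{(a_d)}-y_d^{(0)}\big)=0\qquad(1\leq a_k\leq t).
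\]
Fix the $y_k^{(0)}$ so as to maximise the probability of this last system. Lemma \ref{coll} bounds it by $p^{-\theta t^{d-1}}$, for any fixed positive $\theta<\min\{1,d\lambda\}$. Thus $|F(\cA)|\geq p^{\theta(t/(t+1))^{d-1}}$. This is a contradiction when $t$ is large and $\theta$ is close to $\min\{1,d\lambda\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} N. Arala and S. Chow, Expansion properties of polynomials over finite fields, arXiv:2403.03732.

\bibitem{BL} A. Bhowmick and S. Lovett, Bias vs structure of polynomials in large fields, and applications in information theory, \emph{IEEE Trans. Inform. Theory} \textbf{69} (2023), 963--977.

\bibitem{Bi} B. J. Birch, Forms in many variables, \emph{Proc. Roy. Soc. London Ser. A} \textbf{265} (1962), 245--263.

\bibitem{Bo} J. Bourgain, Multilinear exponential sums in prime fields under optimal entropy condition on the sources, \emph{Geom. Funct. Anal.} \textbf{18} (2009), 1477--1502.

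\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, Estimates for the number of sums and products and for exponential sums in fields of prime order, \emph{J. London Math. Soc.} \textbf{73} (2006), 380--398.

\bibitem{BT} B. Bukh and J. Tsimerman, Sum-product estimates for rational functions, \emph{Proc. London Math. Soc.} \textbf{104} (2012), 1--26.

\bibitem{GaK} M. Z. Garaev and S. V. Konyagin, On polynomial expanders with many variables and applications, arXiv:2608.26349.

\bibitem{GoK} W. T. Gowers and T. Karam, Equidistribution of high-rank polynomials with variables restricted to subsets of $\Fp$, arXiv:2209.04932.

\bibitem{GT} B. Green and T. Tao, The distribution of polynomials over finite fields, with applications to the Gowers norms, \emph{Contrib. Discrete Math.} \textbf{4} (2009), 1--36.

\bibitem{HH} M. Hochster and C. Huneke, Comparison of symbolic and ordinary powers of ideals, \emph{Invent. Math.} \textbf{147} (2002), 349--369.

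\bibitem{Ka} T. Karam, High-rank subtensors of high-rank tensors, arXiv:2207.08030.

\bibitem{Le} M. Lewko, A Szemer\'edi--Trotter theorem in arbitrary fields, arXiv:2609.27023.

\bibitem{MW} D. W. Masser and G. W\"ustholz, Zero estimates on group varieties I, \emph{Invent. Math.} \textbf{64} (1981), 489--516.

\bibitem{MX} C. Miao and R. Xie, The Szemer\'edi--Trotter estimate in finite field with its applications, arXiv:2609.35190.

\bibitem{Mi} L. Mili\'cevi\'c, Polynomial bound for partition rank in terms of analytic rank, \emph{Geom. Funct. Anal.} \textbf{29} (2019), 1503--1530.

\bibitem{Sc} W. M. Schmidt, Bounds for exponential sums, \emph{Acta Arith.} \textbf{44} (1984), 281--297.

\bibitem{Ta} T. Tao, Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets, \emph{Contrib. Discrete Math.} \textbf{10} (2015), 22--98.

\end{thebibliography}

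\end{document}
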